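\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cm}{cm}
\DeclareMathOperator{\ini}{in}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
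\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\begin{document}

\title[A valuative concentration--compactness principle]
{A valuative concentration--compactness principle in K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any compact K\"ahler manifold, we compute the best exponent in the
Moser--Trudinger inequality near a given probability measure. It equals a
stability threshold defined by divisorial valuations whose centers carry that
measure. This gives the optimal coercivity constant of the K-energy modulo
automorphisms on every K\"ahler--Einstein Fano manifold, an analytic
characterization of multipoint Seshadri constants, and an existence theorem for
coupled K\"ahler--Einstein equations in classes that need not be big. The proof
relies on envelopes and multiplier ideals, and needs neither quantization nor
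convexity along geodesics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

From the variational point of view, the K\"ahler--Einstein problem is a
competition between the entropy and the energy of a probability measure
\cite{Ber}. Berman, Boucksom and Jonsson \cite{BBJ} showed that divisorial
valuations decide this competition. In the range where the Ding functional is
convex, the best constant comparing entropy with energy is the stability
threshold $\delta=\inf_v A(v)/S(v)$. Zhang \cite{Zha} removed the convexity
assumption for polarized manifolds.

The number $\delta$ only records the cheapest way for a sequence of measures to
degenerate. In the presence of automorphisms or constraints, or for parameters
larger than $\delta$, one needs the cost of \emph{every} way of degenerating. On
a Riemann surface this is the role of the concentration--compactness principle
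and of the improved Moser--Trudinger inequalities \cite{Aub,Lio,CL,CH}. The
answer there depends only on the atoms of the limit measure. In higher dimension,
mass can concentrate along singular subvarieties of any codimension, at
different rates in different directions, and distinct subvarieties interact. The
purpose of this paper is to give the sharp answer in every dimension.

\subsection*{Main results}

Let $(X,\om)$ be a compact connected K\"ahler manifold of dimension $n$ and
volume $V=\int_X\om^n$. Let $\theta=\theta_0+dd^c\rho$ be a klt current: the form
$\theta_0$ is smooth, $\rho$ is quasi-psh, and $e^{-2\rho}$ is integrable. We
normalize $\rho$ so that $\mu_\theta:=e^{-2\rho}\om^n$ has mass one. No
positivity or cohomological condition is imposed on $\theta$, and the case
$\theta=0$ is already of interest. The \emph{entropy} and the \emph{energy} of a
probability measure $\mu$ are
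\[
\Ent(\mu)=\tfrac12\int_X\log\frac{d\mu}{d\mu_\theta}\,d\mu,\qquad
E^*(\mu)=\sup_{u\in\cH}\Big(E(u)-\int_Xu\,d\mu\Big).
\]
Here $\cH$ is the space of K\"ahler potentials and $E$ is the Monge--Amp\`ere
energy. The \emph{Moser--Trudinger exponent at} a probability measure $\nu$ is
\[
\delta(\nu):=\sup\{\gamma\ge0\mid \Ent-\gamma E^*
\text{ is bounded below on some weak neighborhood of }\nu\}.
\]
Inequalities of this kind always refer to measures of finite entropy.

A \emph{divisorial measure} \cite{BJ23} is a probability measure
$\eta=\sum_im_i\delta_{v_i}$ supported on finitely many divisorial valuations.
The trivial valuation is allowed, and its center is $X$. Such a measure has a log
discrepancy $A_\theta(\eta)=\sum_im_iA_\theta(v_i)$. It also has an energy
$\|\eta\|$, defined in \S\ref{sec:div} by volumes of classes on a blowup of $X$;
for instance $\|\delta_v\|=S(v)$. We say that $\nu$ \emph{carries} $\eta$, and
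write $\eta\preceq\nu$, if
\[
\nu=\sum_im_i\nu_i
\]
with $\nu_i$ a probability measure supported on the center $Z(v_i)$.

\begin{thmA}
For every probability measure $\nu$ on $X$,
\[
\delta(\nu)=\inf\Big\{\frac{A_\theta(\eta)}{\|\eta\|}\ \Big|\
\eta\preceq\nu,\ \|\eta\|>0\Big\}.
\]
\end{thmA}

Thus $\delta(\nu)$ depends on $\nu$ only through the masses it gives to analytic
subsets. It is infinite exactly when all proper analytic subsets have mass zero
(Corollary~\ref{cor:zar}).

Our first application is the sharp form of Aubin's inequality under moment
constraints.

\begin{thmB}
Let $g\colon X\to\R^d$ be continuous with $\int_Xg\,\om^n=0$. The supremum of all
$\gamma$ such that $\Ent-\gamma E^*$ is bounded below on
$\{\mu\mid\int g\,d\mu=0\}$ equals
\[
\delta_g:=\inf\Big\{\frac{A_\theta(\eta)}{\|\eta\|}\ \Big|\
\eta=\sum_im_i\delta_{v_i},\ \|\eta\|>0,\
0\in\sum_im_i\conv g(Z(v_i))\Big\}.
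\]
Suppose moreover that $X$ is Fano, $\om\in c_1(X)$ is K\"ahler--Einstein,
$\theta=0$, $\mu_\theta=V^{-1}\om^n$, and $g$ is the normalized moment map of the
isometry group. Then $\delta_g-1$ is the supremum of all $\sigma$ such that, for
some $C$, the K-energy satisfies
\[
M(\om_u)\ge\sigma\inf_{a\in\Aut^0(X)}(I-J)(a^*\om_u)-C
\quad\text{for all }u\in\cH.
\]
\end{thmB}

The existence of some $\sigma>0$ is Tian's properness conjecture, in the form
proved by Darvas and Rubinstein \cite{DR}. Theorem~B identifies the optimal
slope.

Next we consider concentration at points. On a curve, distinct atoms do not
interact. In higher dimension they do, and the nef cone of the blowup determines
when.

\begin{thmC}
Let $\om\in c_1(L)$ with $L$ ample, and let $\theta=0$. Suppose that
$\nu=m\sum_{l=1}^N\delta_{x_l}+\nu'$, where $m>0$, the points $x_l$ are distinct,
and $\nu'$ charges no proper analytic subset. Put $a=(mV)^{1/n}$. Then
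\[
\delta(\nu)\le\frac{n+1}{a},
\]
with equality iff $L-a\sum_lE_l$ is nef on the blowup of $x_1,\dots,x_N$.
\end{thmC}

For example, the statement of Nagata's conjecture for $N\ge10$ very general
points of $(\mathbb{P}^2,\cO(1))$ is equivalent to
$\delta(\frac1N\sum_l\delta_{x_l})=3\sqrt N$.

Finally, the proof handles several energies at once. Let $f_p\colon X\to X_p$,
$1\le p\le r$, be surjective holomorphic maps onto compact K\"ahler manifolds
$(X_p,\om_p)$ of positive dimension. Write $S_p$ for the invariant $S$ of
$(X_p,\om_p)$.

\begin{thmD}
The supremum of all $\gamma$ such that
$\Ent(\mu)-\gamma\sum_pE^*(f_{p*}\mu)$ is bounded below equals
\[
\inf_v\frac{A_\theta(v)}{\sum_pS_p(f_{p*}v)},
\]
where $v$ runs over the divisorial valuations with nonzero denominator. If this
number exceeds $1$, there are $u_p\in\cE^1(X_p,\om_p)$ such that
\[
\MA(u_p)=f_{p*}\big(e^{-2(u_1\circ f_1+\dots+u_r\circ f_r)}\mu_\theta\big),
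\qquad 1\le p\le r.
\]
\end{thmD}

When every $f_p$ is the identity, these are the twisted form of the coupled
K\"ahler--Einstein equations of \cite{HW}. In general the classes $f_p^*[\om_p]$
are semipositive, and need not be big or rational.

\subsection*{From measures to valuations}

One inequality in Theorem~A is proved by testing on thin tubes around divisors.
For the other, we start from measures $\mu_j\to\nu$ whose entropy and energy have
the same order $t_j\to\infty$, and we must produce a divisorial measure.

We choose a potential $u_j$ that nearly computes $E^*(\mu_j)$, and slice it by
the envelopes of $\min\{0,u_j-t_j\la\}$ for finitely many levels $\la$. These
envelopes stay in a compact set, and two semicontinuity properties then work in
our favor. The energy of $u_j$ is an integral of volumes of contact sets, and
these can only increase in the limit. The entropy of $\mu_j$ controls the
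integrability exponents of the limit envelopes, averaged against pieces of $\nu$.
Resolving a few multiplier ideals turns these exponents into valuations whose
centers carry $\nu$.

\subsection*{Related work}

Taking the infimum over $\nu$ in Theorem~A gives the equality between the global
Moser--Trudinger exponent and the stability threshold. For polarized manifolds
this is Zhang's theorem \cite{Zha}. Darvas and Zhang \cite{DZ} gave a valuative
formula for the slope of the Ding functional along rays in transcendental big
classes, and deduced existence results from it. Their way of combining test
curves with integrability exponents is the closest precedent for our method.

The slicing envelopes are Legendre transforms of geodesic segments, in the spirit
of Ross and Witt Nystr\"om \cite{RW}. The relation between energy and contact
sets is studied in \cite{DL}, and limits of segments are used in \cite{DH}.
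Divisorial measures and their energy are due to Boucksom and Jonsson \cite{BJ23}.
The proof of Theorem~C borrows the monomial degeneration of \cite{dFEM}, and
Fujita's way of reading Seshadri constants from volumes \cite{Fuj}. For coupled
K\"ahler--Einstein metrics in ample classes, see \cite{HW,Zha,FH,AN}.

The uniform Yau--Tian--Donaldson correspondence for constant scalar curvature has
recently been established; see \cite{Tru} and the survey \cite{BJ26}. That work
concerns global coercivity. To our knowledge, no formula for the local exponent
$\delta(\nu)$ was available for $n\ge2$.

We do not decide whether the inequality holds at the endpoint
$\gamma=\delta(\nu)$. Nor do we classify the blowup of \emph{solutions} of the
associated Monge--Amp\`ere equations.

\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:contact} expresses both energies in terms of contact sets.
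\item Section~\ref{sec:entropy} extracts valuations from entropy bounds.
\item Section~\ref{sec:main} proves Theorem~A, for several energies at once.
\item Section~\ref{sec:appl} deduces Theorems~B and~D.
\item Section~\ref{sec:atoms} proves Theorem~C.
\end{itemize}

\section{Energy and contact sets}\label{sec:contact}

This section concerns a single compact K\"ahler manifold $(X,\om)$. We normalize
$dd^c$ by $dd^c\log|z|=\delta_0$, and write $\om_u=\om+dd^cu$ and
$\MA(u)=V^{-1}\om_u^n$. Products of currents are non-pluripolar. The functional
$E$ is increasing, upper semicontinuous in $L^1$, and continuous along decreasing
sequences. It satisfies $E(c)=c$ for constants, and for bounded $u,w\in\PSH$
\begin{equation}\label{eq:concave}
E(w)-E(u)\le\int_X(w-u)\MA(u).
\end{equation}
Every $\om$-psh function is a decreasing limit of K\"ahler potentials. Hence the
supremum defining $E^*$ may also be taken over bounded $\om$-psh functions, or
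over $\cE^1$. See \cite[\S\S1--2]{BBJ} and \cite{BBGZ}.

\subsection{The contact mass}

For $\psi\in\PSH$ with $\psi\le0$, set
\[
\cm(\psi):=V^{-1}\int_{\{\psi=0\}}\om^n\in[0,1].
\]
This quantity increases with $\psi$. By a theorem of Di Nezza and Trapani
\cite{DT}, every such $\psi$ satisfies
\begin{equation}\label{eq:DT}
\mathbf 1_{\{\psi=0\}}\om_\psi^n=\mathbf 1_{\{\psi=0\}}\om^n.
\end{equation}

\begin{lem}\label{lem:usc}
If $\psi_j\le0$ and $\psi_j\to\psi$ in $L^1$, then
$\limsup_j\cm(\psi_j)\le\cm(\psi)$.
\end{lem}

\begin{proof}
Pass to a subsequence that realizes the limsup and converges a.e. Then
$\limsup_j\mathbf 1_{\{\psi_j=0\}}\le\mathbf 1_{\{\psi=0\}}$ a.e., and Fatou's
lemma applies.
\end{proof}

For $u\in\cH$ and $s\in\R$, let $u^{[s]}$ be the largest $\om$-psh function below
$\min\{0,u-s\}$.

\begin{lem}\label{lem:energy}
The function $s\mapsto\cm(u^{[s]})$ is nonincreasing and vanishes for $s>\max u$.
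For any $s_0\le\min u$,
\[
E(u)=s_0+\int_{s_0}^\infty\cm(u^{[s]})\,ds.
\]
\end{lem}

\begin{proof}
The first assertion is clear. The function $P_s:=u^{[s]}+s$ is the envelope of
the continuous obstacle $\min\{u,s\}$. By balayage, $\MA(P_s)$ is carried by
$\{P_s=s\}\cup\{P_s=u\}$. For any $s'\in\R$ we have $P_{s'}-P_s\le s'-s$ on the
first set, and $P_{s'}-P_s\le0$ on the second. So \eqref{eq:concave} and
\eqref{eq:DT} give
\[
E(P_{s'})-E(P_s)\le(s'-s)\cm(u^{[s]}).
\]
Thus $s\mapsto E(P_s)$ is concave, with derivative $\cm(u^{[s]})$ a.e. Finally,
$P_{s_0}=s_0$, and $P_s=u$ for $s\ge\max u$.
\end{proof}

\subsection{Divisorial measures}\label{sec:div}

A \emph{divisorial valuation} is either the trivial valuation $v_\triv$, or
$v=c\ord_F$ with $c\in\R_{>0}$ and $F$ a prime divisor on a smooth modification
$\pi\colon Y\to X$. In the second case, $Z(v)=\pi(F)$ and
$A_X(v)=c(1+\ord_FK_{Y/X})$. For $\psi$ quasi-psh, $v(\psi)$ is $c$ times the
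generic Lelong number of $\psi\circ\pi$ along $F$. Near a smooth point of
$F=\{z_1=0\}$ we have
\begin{equation}\label{eq:siu}
\psi\circ\pi\le\ord_F(\psi)\log|z_1|+O(1);
\end{equation}
see \cite[Appendix B]{BBJ}. We put $A_\theta(v)=A_X(v)-v(\rho)$. All these
numbers are zero for $v_\triv$.

Let $\mathbf v=(v_1,\dots,v_I)$ be divisorial valuations, with the nontrivial
ones realized on a common K\"ahler modification $Y$, and let $c\in\R^I$. If
$c_i>0$ for some trivial $v_i$, set $\vol(\mathbf v\ge c)=0$. Otherwise set
\[
\vol(\mathbf v\ge c):=\vol(\pi^*[\om]-D),
\]
where $D$ is the smallest effective $\R$-divisor on $Y$ with $v_i(D)\ge c_i$ for
all $i$, and the volume is that of \cite{Bou}.

\begin{lem}\label{lem:vol}
If $\psi\in\PSH$ satisfies $\psi\le0$ and $v_i(\psi)\ge c_i$ for all $i$, then
$\cm(\psi)\le V^{-1}\vol(\mathbf v\ge c)$. If this volume is positive, then
equality holds for some such $\psi$.
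\end{lem}

\begin{proof}
We may assume that $c_i\le0$ for all trivial $v_i$. Call $\psi\in\PSH$
\emph{admissible} if $v_i(\psi)\ge c_i$ for all $i$. This is a closed condition
in $L^1$. By Siu's decomposition, the positive currents in $\pi^*[\om]-D$ are
exactly the currents $\pi^*\om_\psi-[D]$ with $\psi$ admissible. By
\cite[\S1]{BEGZ}, the non-pluripolar mass of a positive current is at most the
volume of its class, with equality for minimal singularities in a big class.
Together with \eqref{eq:DT}, this proves the inequality.

If the volume is positive, choose an admissible $\psi_0$ giving a current with
minimal singularities. Put
\[
\psi:=\big(\sup\{\varphi\in\PSH\mid\varphi\le0,\ \varphi\le\psi_0+O(1)\}\big)^*.
\]
Then $\psi$ is admissible and also gives minimal singularities. By
\cite[Theorem 3.8]{DDL}, an envelope of this form satisfies
$\om_\psi^n\le\mathbf 1_{\{\psi=0\}}\om^n$. Hence
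$\vol(\mathbf v\ge c)=\int_X\om_\psi^n\le V\cm(\psi)$.
\end{proof}

For $b\in\R^I$ and any $\la_0\le\min_ib_i$, define
\begin{equation}\label{eq:S}
S(\mathbf v;b):=\la_0+V^{-1}\int_{\la_0}^\infty
\vol\big(\mathbf v\ge(\la-b_i)_i\big)\,d\la.
\end{equation}
The integrand is nonincreasing, equals $V$ for $\la\le\min_ib_i$, and vanishes
for large $\la$. For a single valuation, $S(v;b)=b+S(v)$, where $S(v):=S(v;0)$ is
the usual expected vanishing order. The \emph{energy} of
$\eta=\sum_im_i\delta_{v_i}$ is
\begin{equation}\label{eq:norm}
\|\eta\|:=\sup_{b\in\R^I}\Big(S(\mathbf v;b)-\sum_im_ib_i\Big).
\end{equation}
In the polarized case this is the energy used in \cite{BJ23}.

Removing a valuation from the list can only increase $S(\mathbf v;b)$. If a
valuation is repeated, only the smallest of its parameters $b_i$ matters. So the
list in \eqref{eq:norm} may contain repetitions and zero masses without changing
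$\|\eta\|$. Also $S(\mathbf v;b)\le b_i+S(v_i)$ for each $i$, which gives
\begin{equation}\label{eq:sub}
0\le\|\eta\|\le\sum_im_iS(v_i).
\end{equation}

\section{Entropy and valuations}\label{sec:entropy}

In this section we show that an entropy bound produces valuations with prescribed
centers. From now on, we fix the klt current $\theta$ and the maps
$f_p\colon X\to X_p$ of the introduction. For Theorems~A--C it is enough to take
$r=1$ and $f_1=\mathrm{id}$.

\subsection{Preliminaries}

The entropy is convex, nonnegative and lower semicontinuous. For every Borel
function $g\ge0$,
\begin{equation}\label{eq:ent}
\int_Xg\,d\mu\le\Ent(\mu)+\tfrac12\log\int_Xe^{2g}d\mu_\theta.
\end{equation}
We use the openness theorem \cite{Bern,GZ} and the semicontinuity theorem of
Demailly and Koll\'ar \cite[Main Theorem 0.2]{DK} in the following combined form.

\begin{thm}\label{thm:DK}
Let $\varphi_j\to\varphi$ in $L^1$ be $C\om$-psh functions, with $C$ fixed.
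Suppose that $e^{-2\varphi}$ is integrable near a compact set $K$. Then so is
$e^{-2(1+\e)\varphi}$ for some $\e>0$, and $e^{-2\varphi_j}\to e^{-2\varphi}$ in
$L^1$ on a neighborhood of $K$.
\end{thm}

In particular, $e^{-2\rho}\in L^{1+\e}$ for some $\e>0$. By \eqref{eq:siu}, this
forces $(1+\e)v(\rho)\le A_X(v)$. Hence there is $\e_0>0$ with
\begin{equation}\label{eq:klt}
A_\theta\ge\e_0A_X.
\end{equation}

Let $f=f_p$, and let $u$ be $\om_p$-psh with $\sup u=0$. Then $u\circ f$ is
$C\om$-psh for a fixed $C$, and has supremum $0$. The uniform Skoda estimate and
H\"older's inequality bound $\int e^{-2\alpha u\circ f}d\mu_\theta$ uniformly for
some $\alpha>0$. So \eqref{eq:ent} gives
\begin{equation}\label{eq:skoda}
\int_X|u\circ f|\,d\mu\le C(\Ent(\mu)+1).
\end{equation}
In particular $E^*(f_*\mu)\le C(\Ent(\mu)+1)$.

Since $f$ is generically a submersion, preimages of null sets are null. Together
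with the compactness of normalized $C\om$-psh functions, this shows that
$u\mapsto u\circ f$ is continuous in $L^1$.

For each divisorial valuation $v$ on $X$ there is a divisorial valuation $f_*v$
on $X_p$ with
\[
(f_*v)(\psi)=v(\psi\circ f)\quad\text{for all quasi-psh }\psi.
\]
To see this, let $v=\ord_F$. If $F$ dominates $X_p$, take $f_*v=v_\triv$.
Otherwise, Hironaka's flattening theorem gives modifications on which $F$ maps
onto a prime divisor $F'$. At a general point of $F$, the map has the form
$(z_1^e,z_2,\dots,z_{\dim X_p})$. Pullback by such a map preserves the vanishing
of Lelong numbers, so $f_*v=e\ord_{F'}$ works by Siu's decomposition.

\subsection{Producing valuations}

For $\chi\le0$ quasi-psh and $x\in X$, put
\[
c_x(\chi):=\sup\{c\ge0\mid e^{-2c\chi}\text{ is $\mu_\theta$-integrable near }x\}.
\]
As a function of $x$, this is lower semicontinuous with values in $(0,+\infty]$.

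\begin{lem}\label{lem:cover}
Let $0<c<c'$. The set $\{x\mid c_x(\chi)<c\}$ is covered by the centers of
finitely many divisorial valuations $v$ with $v(\chi)=1$ and $A_\theta(v)\le c'$.
\end{lem}

\begin{proof}
Put $\varphi=c\chi+\rho$, fix a large integer $m$, and let $\fa$ be the
multiplier ideal of $m\varphi$. Choose a log resolution of $\fa$. Locally,
\[
e^{-2\varphi}=\big(|\fa|^2e^{-2m\varphi}\big)^{1/m}\,|\fa|^{-2/m},
\]
and $|\fa|^2e^{-2m\varphi}$ is integrable. If $c_x(\chi)<c$, then $e^{-2\varphi}$
is not integrable near $x$. By H\"older's inequality, neither is
$|\fa|^{-2/(m-1)}$. So one of the finitely many components $F$ of the divisor of
$\fa$ on the resolution has $x$ in its center and satisfies
$\ord_F(\fa)\ge(m-1)A_X(\ord_F)$.

The Ohsawa--Takegoshi theorem gives $\ord_F(\fa)\le m\ord_F(\varphi)$; see
\cite[Appendix B]{BBJ}. Using \eqref{eq:klt}, we get
\[
c\ord_F(\chi)\ge A_\theta(\ord_F)-\tfrac1mA_X(\ord_F)
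\ge\Big(1-\frac1{m\e_0}\Big)A_\theta(\ord_F).
\]
It remains to choose $m$ with $1-(m\e_0)^{-1}\ge c/c'$, and to rescale $\ord_F$.
\end{proof}

\begin{prop}\label{prop:key}
Let $\mu_j\to\nu$ weakly, with $\Ent(\mu_j)\le ht_j$ and $t_j\to\infty$. Let $K$
be a finite set. Suppose that for each $j$ we are given disjoint Borel sets
$B_{j,k}\subset X$ and $C\om$-psh functions $\chi_{j,k}\le0$, for $k\in K$, such
that
\[
\chi_{j,k}\le-t_j\text{ on }B_{j,k},\qquad
\chi_{j,k}\to\chi_k\text{ in }L^1,\qquad
\mu_j(B_{j,k})\to\beta_k.
\]
Then for each $\e>0$ there is a divisorial measure
$\eta=\sum_k\eta_k+m_0\delta_{v_\triv}\preceq\nu$ with $A_\theta(\eta)\le h+\e$,
such that each $\eta_k$ is a positive measure of mass $|\eta_k|\ge\beta_k-\e$,
supported on $\{v\mid v(\chi_k)=1\}$.
\end{prop}

\begin{proof}
After passing to a subsequence, $\mathbf 1_{B_{j,k}}\mu_j$ converges to a measure
$\nu_k$ of mass $\beta_k$, and $\sum_k\nu_k\le\nu$. We claim that
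\begin{equation}\label{eq:claim}
\sum_k\int_Xc_x(\chi_k)\,d\nu_k(x)\le h.
\end{equation}
Choose continuous functions with $0\le g_k(x)<c_x(\chi_k)$. Each point $x$ has a
neighborhood on which $g_k<c$ for some constant $c<c_x(\chi_k)$. Apply
Theorem~\ref{thm:DK} to $c\chi_{j,k}+\rho$ at $x$, and cover $X$ by finitely many
of the resulting neighborhoods. This shows that
$\int e^{-2g_k\chi_{j,k}}d\mu_\theta$ stays bounded for large $j$.

The function $G_j:=t_j\sum_kg_k\mathbf 1_{B_{j,k}}$ satisfies
$e^{2G_j}\le1+\sum_ke^{-2g_k\chi_{j,k}}$. So \eqref{eq:ent} gives
\[
t_j\sum_k\int_{B_{j,k}}g_k\,d\mu_j\le ht_j+O(1),
\]
and therefore $\sum_k\int g_k\,d\nu_k\le h$. Letting $g_k$ increase to the lower
semicontinuous function $x\mapsto c_x(\chi_k)$ proves \eqref{eq:claim}.

In particular, $c_x(\chi_k)$ is finite $\nu_k$-a.e. Put $\kappa=\e/2$ and
\[
T_{k,i}:=\{x\mid(i-1)\kappa\le c_x(\chi_k)<i\kappa\},\qquad i\ge1.
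\]
Finitely many of these sets contain all but $\e$ of the mass of $\nu_k$. By
Lemma~\ref{lem:cover}, each $T_{k,i}$ has a finite Borel partition into sets
$T\subset Z(v_T)$, where $v_T(\chi_k)=1$ and
\[
A_\theta(v_T)\le(i+1)\kappa\le c_x(\chi_k)+\e\quad\text{for }x\in T.
\]
Let $\eta_k=\sum_T\nu_k(T)\delta_{v_T}$, summed over these finitely many sets,
and put the remaining mass on $v_\triv$. The measures $\mathbf 1_T\nu_k$ and what
is left of $\nu$ show that $\eta\preceq\nu$. The bound on $A_\theta(\eta)$
follows from \eqref{eq:claim}.
\end{proof}

\subsection{Truncation}

The next lemma says that the energy is computed by potentials whose oscillation
is comparable to the entropy.

\begin{lem}\label{lem:trunc}
Given $h,\e>0$, there is $R>0$ with the following property. If $t\ge1$ and
$\Ent(\mu)\le ht$, then for each $p$ there is $u\in\cH(X_p,\om_p)$ with
\[
\sup u=0,\qquad u\ge-Rt,\qquad
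E(u)-\int_Xu\circ f_p\,d\mu\ge E^*(f_{p*}\mu)-\e t.
\]
\end{lem}

\begin{proof}
Write $f=f_p$, assume $\e\le1$, and put $\Lambda=3(h+1)/\e$. There is $\kappa>0$
such that every $\om_p$-psh function $\psi\le0$ with $\cm(\psi)\ge1-\kappa$
satisfies
\begin{equation}\label{eq:small}
\int_Xe^{-2\Lambda\psi\circ f}d\mu_\theta\le2.
\end{equation}
Indeed, if $\cm(\psi_j)\to1$, then $\psi_j\to0$ by compactness and
Lemma~\ref{lem:usc}. The integrals then tend to $1$, by Theorem~\ref{thm:DK}
applied to $\Lambda\psi_j\circ f+\rho$.

Choose $w\in\cH(X_p,\om_p)$ with $\sup w=0$ that computes $E^*(f_*\mu)$ up to
$\e t/3$. Since $E^*\ge0$, \eqref{eq:skoda} gives $-E(w)\le C_1t$, with $C_1$
independent of $\mu$ and $t$. Put $\psi=w^{[-Rt]}$. By Lemma~\ref{lem:energy},
\[
C_1t\ge\int_{-\infty}^0\big(1-\cm(w^{[s]})\big)\,ds\ge Rt\,(1-\cm(\psi)).
\]
So \eqref{eq:small} holds once $R\ge C_1/\kappa$. Then \eqref{eq:ent} gives
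$\int|\psi\circ f|\,d\mu\le\e t/3$.

The function $w':=\max\{w,-Rt\}$ satisfies $0\le w'-w\le-\psi$ and
$E(w')\ge E(w)$. It therefore computes $E^*(f_*\mu)$ up to $2\e t/3$. Take for
$u$ a regularized maximum of $w$ and $-Rt$ that is sufficiently close to $w'$.
\end{proof}

\section{The concentration--compactness principle}\label{sec:main}

In this section we prove Theorem~A, in a form that includes the maps $f_p$. Put
\[
E_f^*(\mu):=\sum_pE^*(f_{p*}\mu),\qquad \|\eta\|_f:=\sum_p\|f_{p*}\eta\|,
\]
and define $\delta_f(\nu)$ as in the introduction, with $E_f^*$ in place of
$E^*$.

\begin{thm}\label{thm:main}
For every probability measure $\nu$,
\[
\delta_f(\nu)=\inf\big\{A_\theta(\eta)/\|\eta\|_f\ \big|\
\eta\preceq\nu,\ \|\eta\|_f>0\big\}.
\]
\end{thm}

\subsection{From valuations to measures}

\begin{prop}\label{prop:test}
Let $\eta\preceq\nu$ and $\e>0$. There are a constant $C$ and $\om_p$-psh
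functions $u_t^p$, $t\ge1$, with $|u_t^p|\le Ct$ and the following property.
Every neighborhood $\cU$ of $\nu$ contains measures $\mu_t$, $t\gg1$, with smooth
density, such that
\begin{align*}
\Ent(\mu_t)&\le tA_\theta(\eta)+O(1),\\
\sum_p\Big(E(u_t^p)-\int_Xu_t^p\circ f_p\,d\mu_t\Big)&\ge t(\|\eta\|_f-\e)-O(1).
\end{align*}
\end{prop}

\begin{proof}
Write $\eta=\sum_im_i\delta_{v_i}$ and $\nu=\sum_im_i\nu_i$.

\emph{The potentials.} Fix $p$. Choose $b$ nearly optimal in \eqref{eq:norm} for
the list $(f_{p*}v_i)_i$, and approximate \eqref{eq:S} by a lower Riemann sum.
Lemma~\ref{lem:vol} gives levels $\min_ib_i=\la_0<\dots<\la_q$ and $\om_p$-psh
functions $\psi_l\le0$, with $\psi_0=0$, such that
$v_i(\psi_l\circ f_p)\ge\la_l-b_i$ for all $i,l$, and
\[
\Sigma:=\la_0+\sum_{l=1}^q(\la_l-\la_{l-1})\cm(\psi_l)
\ge\|f_{p*}\eta\|+\sum_im_ib_i-\e/r.
\]
Put $u_t^p:=\max_l(\psi_l+t\la_l)$, so that $t\la_0\le u_t^p\le t\la_q$.

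If $u\ge u_t^p$ is a K\"ahler potential, then $u^{[s]}\ge\psi_l$ for
$s\le t\la_l$. Hence $E(u)\ge t\Sigma$ by Lemma~\ref{lem:energy}. Letting $u$
decrease to $u_t^p$, we get
\begin{equation}\label{eq:Etest}
E(u_t^p)\ge t\Sigma.
\end{equation}

\emph{The measures.} Let $v_i=c\ord_F$ be nontrivial. The measure $\nu_i$ can be
approximated by convex combinations of Dirac masses at points $\pi(y)$, with
$y\in F$ general. At such a point $y$, choose coordinates $(z_1,z')$ with
$F=\{z_1=0\}$. Near $y$, the map $\pi$ is injective off $F$, and its Jacobian is
comparable to $|z_1|^{A_X(\ord_F)-1}$.

Fix a smooth probability density supported in $\{1<|z_1|<2,\ |z'|<\kappa\}$, with
$\kappa$ small. Push it forward by $z_1\mapsto e^{-ct}z_1$, and then by $\pi$.
The result has density $O(e^{2tA_X(v_i)})$ with respect to $\om^n$. On its
support, \eqref{eq:siu} gives
\[
\rho\le-tv_i(\rho)+O(1),\qquad u_t^p\circ f_p\le tb_i+O(1).
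\]
In particular, its entropy is at most $tA_\theta(v_i)+O(1)$.

If $v_i$ is trivial, approximate $\nu_i$ by a fixed smooth measure. Its entropy
is finite, and $u_t^p\le tb_i$ everywhere because all $\la_l\le b_i$.

Let $\mu_t$ be the corresponding convex combination of all these measures. If the
approximations are close enough and $\kappa$ is small, then $\mu_t\in\cU$ for
large $t$. The first estimate follows from the convexity of entropy, and the
second from \eqref{eq:Etest}.
\end{proof}

\subsection{From measures to valuations}

\begin{prop}\label{prop:extract}
Let $\mu_j\to\nu$, with $t_j:=E_f^*(\mu_j)$ finite and tending to infinity, and
suppose that $\Ent(\mu_j)\le ht_j$. For every $\e>0$ there is $\eta\preceq\nu$
with
\[
A_\theta(\eta)\le h+\e,\qquad\|\eta\|_f\ge1-4r\e.
\]
\end{prop}

\begin{proof}
\emph{Step 1: slicing.} Lemma~\ref{lem:trunc} gives $R$ and K\"ahler potentials
$u_j^p$ with $\sup u_j^p=0$ and $u_j^p\ge-Rt_j$, such that
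\begin{equation}\label{eq:opt}
\sum_pt_j^{-1}\Big(E(u_j^p)-\int_Xu_j^p\circ f_p\,d\mu_j\Big)\ge1-r\e.
\end{equation}
Choose $q\ge2$ with $\kappa:=R/q\le\e$. For $0\le l\le q$, put
\[
\la_l:=-R+l\kappa,\qquad\psi_{j,l}^p:=(u_j^p)^{[t_j\la_l]}.
\]
Since $u_j^p\le\psi_{j,l}^p\le0$, these functions have supremum $0$. Passing to a
subsequence, we may assume that $\psi_{j,l}^p\to\psi_l^p$ in $L^1$.
Lemmas~\ref{lem:energy} and~\ref{lem:usc} give
\begin{equation}\label{eq:Eupper}
t_j^{-1}E(u_j^p)\le\la_0+\kappa\sum_{l=0}^{q-1}\cm(\psi_{j,l}^p)
\le\la_0+\kappa\sum_{l=1}^q\cm(\psi_l^p)+\e+o(1).
\end{equation}

\emph{Step 2: the divisorial measure.} For $k\in\{1,\dots,q\}^r$, let $B_{j,k}$
be the set of $x\in X$ such that, for each $p$, the index $k_p$ is the smallest
$l\ge1$ with $u_j^p(f_p(x))\le t_j\la_l$. These sets partition $X$, and we may
assume that $\mu_j(B_{j,k})\to\beta_k$. Let $K$ be the set of all
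$k\ne(q,\dots,q)$. Since $\la_q=0$,
\begin{equation}\label{eq:Ulower}
t_j^{-1}\int_Xu_j^p\circ f_p\,d\mu_j\ge\sum_{k\in K}\beta_k\la_{k_p}-\e-o(1).
\end{equation}
For $k\in K$, set
\[
\chi_{j,k}:=\max\Big\{\frac{\psi_{j,l}^p\circ f_p}{\la_l-\la_{k_p}}\ \Big|\
1\le p\le r,\ k_p<l\le q\Big\}.
\]
These functions are nonpositive and $C\om$-psh, with $C$ independent of $j$. They
converge in $L^1$ to the function $\chi_k$ given by the same formula with
$\psi_l^p$ in place of $\psi_{j,l}^p$. From $\psi_{j,l}^p\le u_j^p-t_j\la_l$ we
get $\chi_{j,k}\le-t_j$ on $B_{j,k}$.

Apply Proposition~\ref{prop:key} with error $\min\{\e,\e/(R\,\#K)\}$. We obtain
$\eta=\sum_k\eta_k+m_0\delta_{v_\triv}\preceq\nu$ with $A_\theta(\eta)\le h+\e$.
Since $-R\le\la_{k_p}\le0$, it satisfies
\begin{equation}\label{eq:masses}
\sum_k|\eta_k|\la_{k_p}\le\sum_k\beta_k\la_{k_p}+\e.
\end{equation}

\emph{Step 3: its energy.} Fix $p$. List the valuations $v_i$ in the supports of
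the $\eta_k$, with repetitions, together with $v_\triv$. Put $b_i=\la_{k_p}$ for
those coming from $\eta_k$, and $b_i=0$ for $v_\triv$. Then
\[
(f_{p*}v_i)(\psi_l^p)\ge\la_l-b_i\quad\text{for all }i\text{ and }l.
\]
Indeed, the right-hand side is positive only if $v_i$ comes from some $\eta_k$
and $l>k_p$. In that case the inequality follows from $v_i(\chi_k)=1$ and
$\psi_l^p\circ f_p\le(\la_l-\la_{k_p})\chi_k$.

By Lemma~\ref{lem:vol} and the monotonicity of the integrand in \eqref{eq:S},
\[
\|f_{p*}\eta\|\ge\la_0+\kappa\sum_{l=1}^q\cm(\psi_l^p)-\sum_k|\eta_k|\la_{k_p}.
\]
By \eqref{eq:Eupper}--\eqref{eq:masses}, the right-hand side is at least
\[
t_j^{-1}\Big(E(u_j^p)-\int_Xu_j^p\circ f_p\,d\mu_j\Big)-3\e-o(1).
\]
Now sum over $p$ and use \eqref{eq:opt}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that $\Ent\ge\gamma E_f^*-C$ near $\nu$, with $\gamma\ge0$, and let
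$\eta\preceq\nu$. Apply this inequality to the measures of
Proposition~\ref{prop:test}. Letting $t\to\infty$ and then $\e\to0$ gives
$A_\theta(\eta)\ge\gamma\|\eta\|_f$. So $\delta_f(\nu)$ is at most the infimum.

Conversely, let $\gamma>\delta_f(\nu)$. There are measures $\mu_j\to\nu$ of
finite entropy with $\Ent(\mu_j)\le\gamma E_f^*(\mu_j)-j$. Their energies are
finite by \eqref{eq:skoda}, and tend to infinity. Proposition~\ref{prop:extract},
with $h=\gamma$ and $\e\to0$, shows that the infimum is at most $\gamma$. \qed

\smallskip
Theorem~A is the case $r=1$, $f_1=\mathrm{id}$.

\begin{cor}\label{cor:zar}
The exponent $\delta(\nu)$ is determined by the masses $\nu(Z)$ of the closed
analytic subsets $Z\subset X$. It is infinite iff $\nu(Z)=0$ for all such
$Z\ne X$.
\end{cor}

\begin{proof}
Apply the max-flow min-cut theorem to the finite partition of $X$ generated by
the centers of the $v_i$. It shows that $\eta\preceq\nu$ iff
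$\sum_{i\in J}m_i\le\nu(\bigcup_{i\in J}Z(v_i))$ for every set of indices $J$.
This proves the first assertion.

If $\nu$ charges no proper analytic subset, it carries only $\delta_{v_\triv}$,
which has zero energy. Otherwise it carries
$\eta=m\delta_v+(1-m)\delta_{v_\triv}$ for some nontrivial $v$ and some $m>0$.
Then
\[
\|\eta\|\ge\int_0^b\big(V^{-1}\vol(v\ge\la)-1+m\big)\,d\la>0
\]
for small $b>0$, by the continuity of the volume.
\end{proof}

\section{Sharp inequalities and canonical metrics}\label{sec:appl}

We now deduce Theorems~B and~D. Both proofs use the following remark. If
$\gamma<\delta_f(\nu)$ for all $\nu$ in a weakly closed set $\mathcal C$, then
$\Ent-\gamma E_f^*$ is bounded below on $\mathcal C$, because $\mathcal C$ is
compact.

\subsection{Proof of Theorem B}

Let $\mathcal C=\{\mu\mid\int g\,d\mu=0\}$. The condition
$0\in\sum_im_i\conv g(Z(v_i))$ says exactly that some $\nu\in\mathcal C$ carries
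$\eta$. By Theorem~A and the remark above, $\Ent-\gamma E^*$ is bounded below on
$\mathcal C$ for all $\gamma<\delta_g$.

Conversely, let $\gamma\ge0$, and suppose that $\Ent-\gamma E^*$ is bounded below
on the smooth positive measures in $\mathcal C$. Let
$\eta\preceq\nu\in\mathcal C$. Fix $\e>0$, take $u_t$ and $C$ from
Proposition~\ref{prop:test}, and fix $s\in(0,1)$.

The map $\phi\mapsto\int g\phi\,\om^n$, defined on smooth functions of mean zero,
is onto the linear span of $g(X)$. Indeed, a linear form vanishing on its image
is constant on $g(X)$, hence zero there. So if $\cU$ is small enough, there are
smooth probability measures $\tau_t$, with density between $1/2$ and $3/2$
relative to $V^{-1}\om^n$, such that
\[
\mu_t':=(1-s)\mu_t+s\tau_t\in\mathcal C.
\]
These measures are smooth and positive, and they satisfy
\[
\Ent(\mu_t')\le tA_\theta(\eta)+O(1),\qquad
E^*(\mu_t')\ge t(\|\eta\|-\e-2Cs)-O(1).
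\]
Let $t\to\infty$, then $s\to0$, then $\e\to0$. We get $\gamma\le\delta_g$, which
proves the first assertion.

In the Fano case, put $\mu=\MA(u)$. Then $(I-J)(\om_u)=E^*(\mu)$ and
$M(\om_u)=\Ent(\mu)-E^*(\mu)$. Moreover, $M$ is $\Aut^0(X)$-invariant because the
Futaki invariant vanishes. For $a\in\Aut^0(X)$, write
$(a^{-1})^*\om=\om+dd^c\varphi_a$ with $E(\varphi_a)=0$. Changing the reference
form in the definition of $E^*$ gives
\[
(I-J)(a^*\om_u)=E^*(\mu)+\int_X\varphi_a\,d\mu.
\]
By Matsushima's theorem and the polar decomposition, the functions $\varphi_a$
fill out the geodesics through $0$ generated by the gradients of the functions
$\langle\xi,g\rangle$, $\xi\in\R^d$. Each such geodesic is pointwise convex in
time. After a fixed rescaling of time, its initial velocity is
$\langle\xi,g\rangle$.

It follows that $I-J$ is minimal at $\om_u$ along its orbit iff
$\mu\in\mathcal C$. The minimum on each orbit is attained. Indeed,
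$\int\varphi_a\,d\mu\ge\sup\varphi_a-C_\mu$, and at time one
$\sup\varphi_a\ge\sup_X\langle\xi,g\rangle$, which tends to infinity with $\xi$.

By Yau's theorem, every smooth positive probability measure has the form
$\MA(u)$. So the inequality in Theorem~B holds with slope $\sigma$ iff
$\Ent-(1+\sigma)E^*$ is bounded below on the smooth positive measures in
$\mathcal C$. The two arguments above show that the supremum of such $\sigma$ is
$\delta_g-1$. \qed

\subsection{Proof of Theorem D}

Every divisorial measure is carried by some $\nu$. By Theorem~\ref{thm:main} and
compactness, the best global exponent is $\inf_\eta A_\theta(\eta)/\|\eta\|_f$.
By \eqref{eq:sub}, it suffices to take Dirac masses in this infimum. This proves
the first assertion.

Now assume that $\Ent\ge\gamma E_f^*-C$ with $\gamma>1$, and put
$F=\Ent-E_f^*$. Then $F\ge(1-\gamma^{-1})\Ent-C$. So a minimizing sequence
$\mu_j$ has bounded entropy, and its densities are uniformly integrable. After
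passing to a subsequence, they converge weakly in $L^1(\mu_\theta)$ to the
density of a probability measure $\mu$.

Fix $p$ and $\e$, and take potentials $u_j$ from Lemma~\ref{lem:trunc} with
$t=1$. They are uniformly bounded. Any subsequence has a further subsequence
converging a.e.\ to a bounded $\om_p$-psh function $u$. Along it,
$\int u_j\circ f_p\,d\mu_j\to\int u\circ f_p\,d\mu$ by Egorov's theorem, and
$\limsup E(u_j)\le E(u)$. Hence
\[
\limsup_jE^*(f_{p*}\mu_j)\le E^*(f_{p*}\mu)+\e.
\]
Since $\e$ is arbitrary and the entropy is lower semicontinuous, $\mu$ minimizes
$F$.

By \cite{BBGZ}, the finite energy measure $f_{p*}\mu$ equals $\MA(u_p)$ for some
$u_p\in\cE^1$, and $u_p$ attains the supremum defining $E^*(f_{p*}\mu)$. Put
$w=\sum_pu_p\circ f_p$. For every $\tau$ of finite entropy,
\[
\Ent(\tau)+\gamma\int w\,d\tau\ge\gamma\sum_pE(u_p)-C.
\]
Take $\tau$ proportional to $e^{-2\gamma\max\{w,-R\}}\mu_\theta$ and let
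$R\to\infty$. This shows that $e^{-2\gamma w}\in L^1(\mu_\theta)$. After adding a
constant to $u_1$, the measure $\mu':=e^{-2w}\mu_\theta$ therefore has mass one
and finite entropy. Now
\[
F(\mu')\le-\sum_pE(u_p),\qquad
F(\mu)=\tfrac12\int\log\frac{d\mu}{d\mu'}\,d\mu-\sum_pE(u_p).
\]
Since $\mu$ is a minimizer, the relative entropy on the right vanishes. Hence
$\mu=\mu'$, which is the required system. \qed

\section{Concentration at points}\label{sec:atoms}

In this section $X$ is projective, $\om\in c_1(L)$ and $\theta=0$. We write
$A=A_X$, and $\Gamma=\sum_lE_l$ for the exceptional divisor of the blowup of
$x_1,\dots,x_N$. Volumes can now be computed by counting sections.

\subsection{A monomial bound}

Fix local parameters at a point $x$. For $0\ne s\in\cO_{X,x}$, let
$\ini(s)\in\mathbb{N}^n$ be the exponent of the first monomial of $s$. Monomials
are ordered by increasing degree, and then lexicographically.

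\begin{lem}\label{lem:mono}
Let $v$ be a divisorial valuation with $x\in Z(v)$. There is $w\in\R_{\ge0}^n$
with $\sum_iw_i=A(v)$ such that $\langle w,\ini(s)\rangle\ge v(s)$ for all
$s\ne0$.
\end{lem}

\begin{proof}
We may assume that $v$ is nontrivial. Rescaling the parameters with suitable
positive weights degenerates $s$ to its first monomial. By the semicontinuity of
log canonical thresholds \cite{DK}, whenever $v(s)>0$ we have
\[
\frac1{\max_i\ini(s)_i}=\lct(z^{\ini(s)})\le\lct_x(s)\le\frac{A(v)}{v(s)}.
\]
Both $\ini$ and $v$ are additive on products. So the closure of
$\{\ini(s)/v(s)\mid v(s)>0\}$ is convex. By the inequality above, it misses the
open convex set $\{y\in\R^n\mid y_i<1/A(v)\text{ for all }i\}$. A separating
hyperplane gives $w$.
\end{proof}

\subsection{Proof of Theorem C}

\emph{The upper bound.} The measure $\nu$ carries
\[
\eta=m\sum_l\delta_{\ord_{E_l}}+(1-Nm)\delta_{v_\triv},
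\]
and $A(\eta)=Nmn$. Take $b=0$ on the $\ord_{E_l}$ and $b=a$ on $v_\triv$.
Counting jets gives $\vol(L-\la\Gamma)\ge V-N\la^n$, so
\begin{equation}\label{eq:atoms}
\|\eta\|\ge V^{-1}\int_0^a\vol(L-\la\Gamma)\,d\la-(1-Nm)a\ge\frac{Nmna}{n+1}.
\end{equation}
By Theorem~A, $\delta(\nu)\le(n+1)/a$.

\emph{Equality implies nefness.} If $n=1$, then $L-a\Gamma$ has degree
$V(1-Nm)\ge0$. So let $n\ge2$. Equality in \eqref{eq:atoms} forces
$\vol(L-\la\Gamma)=V-N\la^n$ on $[0,a]$.

Let $\la>0$ be rational. The groups $H^i(k(L-\la\Gamma))$ vanish for $i\ge2$ and
$k$ large and divisible, because fat points have no higher cohomology. If
$\la<a$, Riemann--Roch then gives $h^1(k(L-\la\Gamma))=o(k^n)$.

By \cite{dFKL}, if a divisor $D$ is not ample and $H$ is ample, then for every
small rational $\e>0$ some higher cohomology group of the multiples of $D-\e H$
has maximal growth. Apply this with $D=L-\la\Gamma$ and $H=L-\la'\Gamma$, where
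$\la'>0$ is small. Then $D-\e H$ is proportional to $L-\la''\Gamma$ with $\la''$
close to $\la$. So $L-\la\Gamma$ is ample for all rational $\la\in(0,a)$, and
$L-a\Gamma$ is nef.

\emph{Nefness implies equality.} Let $\eta=\sum_im_i\delta_{v_i}\preceq\nu$ and
$b\in\R^I$. By Theorem~A, it suffices to show that
\begin{equation}\label{eq:goal}
S(\mathbf v;b)\le\sum_im_i\Big(b_i+\frac{a\,A(v_i)}{n+1}\Big).
\end{equation}
The measure $\nu'$ charges no proper center. After repeating valuations, we can
therefore split the indices into $N+1$ groups. For $1\le l\le N$, group $l$ has
mass $m$, and its centers contain $x_l$. Group $0$ has mass $1-Nm$ and consists
of trivial valuations. It is omitted if $Nm=1$.

In each group, keep only an index minimizing $b_i+aA(v_i)/(n+1)$, and give it the
whole mass of the group. This can only increase the left side of
\eqref{eq:goal} and decrease the right side. So we may assume that the list is
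$v_0,v_1,\dots,v_N$.

Let $w_l$ be given by Lemma~\ref{lem:mono} for $(v_l,x_l)$. Let $\Delta$ be the
unit simplex in $\R_{\ge0}^n$. For rational $a'\in(0,a)$, the class $L-a'\Gamma$
is ample. Hence the map
\[
H^0(X,kL)\to\bigoplus_l\cO_{X,x_l}/\fm_{x_l}^{a'k}
\]
is onto for $k$ large and divisible. By Lemma~\ref{lem:mono}, the image of the
ideal $\{v_l\ge k(\la-b_l)\}$ in the $l$-th summand has codimension at least
\[
\#\big\{y\in\mathbb{N}^n\ \big|\ |y|<a'k,\ \langle w_l,y\rangle<k(\la-b_l)\big\}.
\]
Letting $k\to\infty$ and then $a'\to a$, we obtain
\begin{equation}\label{eq:tail}
V-\vol\big(\mathbf v\ge(\la-b_l)_l\big)\ge
n!\sum_{l=1}^N\big|\{y\in a\Delta\mid b_l+\langle w_l,y\rangle<\la\}\big|.
\end{equation}
If group $0$ is present, the volume also vanishes for $\la>b_0$.

Define a random variable $W$ as follows. With probability $1-Nm$ it equals $b_0$.
For each $l$, with probability $m$ it equals $b_l+\langle w_l,y\rangle$, where
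$y$ is uniform in $a\Delta$. Since $n!\,|a\Delta|=a^n=mV$, the two facts above
say that
\[
V^{-1}\vol\big(\mathbf v\ge(\la-b_l)_l\big)\le\mathrm{Prob}(W\ge\la).
\]
So $S(\mathbf v;b)$ is at most the expectation of $W$. Each coordinate has mean
$a/(n+1)$ on $a\Delta$, so this expectation is the right side of
\eqref{eq:goal}. \qed

\end{document}
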